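\documentclass[letterpaper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{claim}[lemma]{Claim}
\newtheorem{observation}[lemma]{Observation}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\opt}{\textsc{opt}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\MM}{\mathsf{MM}}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\ex}{ex}
\newcommand{\smparagraph}[1]{\par\addvspace{0.2cm}\noindent\textbf{#1}}
\newcommand{\framedtext}[1]{\par\addvspace{0.2cm}\noindent\fbox{\begin{minipage}{0.975\textwidth}#1\end{minipage}}\par\addvspace{0.2cm}}

\title{Stochastic Matching with $O\!\left(\frac{1}{\eps p}+\frac{1}{\eps^2}\right)$ Queries per Vertex}
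\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the \emph{stochastic matching} problem, each edge of a known graph $G$ is realized independently with probability at least $p$. Before seeing the realization, we must choose a subgraph $Q$ of small maximum degree whose realized edges contain, in expectation, a $(1-\eps)$-approximate maximum matching of the realized graph.

We prove that maximum degree $O(\frac{1}{\eps p}+\frac{1}{\eps^2})$ suffices, even in edge-weighted general graphs. The best previous bounds were $O(\frac{1}{\eps^2p}+\frac{1}{\eps^3})$ for unweighted graphs and $O_\eps(1/p)$, with a rapidly growing dependence on $\eps$, for weighted graphs.

The first term of our bound was known to be necessary. We show that the second is necessary too, up to a factor $\eps^{o(1)}$, already for unweighted bipartite graphs and $p=1/2$. The optimal degree is therefore $\Theta(\frac1{\eps p})$ for $p\le\eps$ and $\eps^{-2+o(1)}$ for $\eps\le p\le 1/2$.
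\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

An instance of \emph{stochastic matching} consists of a graph $G=(V,E)$ with weights $w_e\ge0$ and probabilities $p_e\ge p>0$. Each edge $e$ is \emph{realized} independently with probability $p_e$. Without seeing the outcome, we choose a subgraph $Q$ of $G$ to \emph{query}. We ask for two things:
\begin{enumerate}[itemsep=0pt,topsep=4pt]
\item The expected weight of a maximum matching among the realized edges of $Q$ is at least $1-\eps$ times the same quantity for $G$. Such a $Q$ is a \emph{$(1-\eps)$-approximation}.
\item The maximum degree of $Q$ is bounded by a function of $\eps$ and $p$ that is as small as possible.
\end{enumerate}

\smparagraph{Applications.} Blum et al.~\cite{Blum15} introduced the problem as a model of kidney exchange. There a query is a compatibility test, and the degree of $Q$ is the number of tests that one patient undergoes. One can also regard $Q$ as a matching sparsifier that tolerates random edge failures~\cite{AB19}.

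\smparagraph{Related work.} For unweighted graphs, a sequence of papers~\cite{Blum15,AKL16,AKL17,BFHR19,AB19} raised the approximation factor from about $1/2$ to about $2/3$. Behnezhad, Derakhshan, and Hajiaghayi~\cite{BDH20} were the first to reach $1-\eps$. Their degree is quasi-polynomial in $1/p$ and triply exponential in $1/\eps$, and they conjectured that $\mathrm{poly}(1/\eps p)$ suffices. Azarmehr, Behnezhad, Ghafari, and Rubinfeld~\cite{ABGR25} obtained $(1/p)^{O_\eps(1)}$. Behnezhad~\cite{Beh26} recently proved the conjecture with degree $O(\log(1/\eps)/(\eps^4p))$. The same paper improves this to $O(\frac1{\eps^2p}+\frac1{\eps^3})$ with a modified algorithm and gives a lower bound of $\Omega(\frac1{\eps p})$.

For weighted graphs, Behnezhad and Derakhshan~\cite{BD20} obtained a degree independent of the size of $G$. Derakhshan, Ghasemi, and Yu~\cite{DGY26} recently reduced it to $O_\eps(1/p)$. Their constant comes from iterating a rapidly growing function $\Theta(1/\eps)$ times. So the dependence on $p$ was settled, while the dependence on $\eps$ was open in both settings.

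\smparagraph{Our results.} We give one bound that covers both settings.

\framedtext{\begin{theorem}\label{thm:main}
For every $\eps\in(0,1)$ and every edge-weighted graph $G$ with realization probabilities $p_e\ge p$, there is a $(1-\eps)$-approximation $Q$ of maximum degree
\[
O\left(\frac1{\eps p}+\frac1{\eps^2}\right).
\]
A randomized algorithm achieves this guarantee in expectation in polynomial time.
\end{theorem}}

Given the lower bound of~\cite{Beh26}, one might expect the answer to be $\Theta(\frac1{\eps p})$ for all $p$. Our second theorem shows that it is not. Part~1 is the bound of~\cite{Beh26}, for which we include a short proof. Part~2 is new.

\framedtext{\begin{theorem}\label{thm:lower}
Let $p\le1/2$. There are unweighted bipartite graphs, with $p_e=p$ for all $e$, on which every $(1-\eps)$-approximation has maximum degree greater than
\begin{enumerate}[itemsep=0pt,topsep=3pt]
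\item $1/(32\eps p)$, for every $\eps\le1/8$;
\item $\eps^{-2+\delta}$, for every $\delta>0$ and every $\eps\le\eps_0(\delta)$.
\end{enumerate}
\end{theorem}}

\begin{remark}
For small $\eps$, the two theorems determine the optimal degree up to a constant factor when $p\le\eps$. When $\eps<p\le1/2$ they determine its exponent but leave a gap of $\eps^{-o(1)}$, which we do not close. We prove no lower bound for uniform probabilities $p>1/2$.
\end{remark}

\smparagraph{The algorithm.} Let $q_e$ be the probability that $e$ belongs to the maximum realized matching. Each vertex $v$ computes a threshold $\tau_v$ such that sampling its edges with probabilities $\min\{1,q_e/\tau_v\}$ would give it expected degree at most $D$. Each edge is then sampled using the larger threshold of its two endpoints. Independent sampling in proportion to $q_e$ was used for sparsification by Dughmi, Kalayci, and Patel~\cite{DKP23}. Our algorithm differs from the union of sampled matchings~\cite{BFHR19} analyzed in~\cite{BDH20,Beh26,DGY26}, and we do not claim our bound for that algorithm.

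\smparagraph{The Ruzsa--Szemer\'edi barrier.} Assadi, Khanna, and Li~\cite{AKL16} used Ruzsa--Szemer\'edi graphs~\cite{RS78} to show that bounded degree does not suffice when a few realizations may be correlated. Independence removes this obstacle for fixed $\eps$~\cite{BDH20}. Theorem~\ref{thm:lower} shows that part of it survives: independent edges can reproduce the correlated instance on a group of about $1/\eps^2$ vertices. Theorem~\ref{thm:main} shows that no larger obstacle exists.

\smparagraph{Organization of the paper.} Section~\ref{sec:techniques} is an informal overview and Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:algorithm} presents the algorithm and states two lemmas, from which Section~\ref{sec:analysis} derives Theorem~\ref{thm:main}. The lemmas are proved in Sections~\ref{sec:gain} and~\ref{sec:schedule}. Section~\ref{sec:lower} proves Theorem~\ref{thm:lower}, and Section~\ref{sec:deferred} contains two routine proofs.

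\section{Our Techniques}\label{sec:techniques}

Following~\cite{BFHR19,BDH20}, we separate \emph{crucial} edges, which are always sampled, from \emph{non-crucial} ones. The earlier $(1-\eps)$-analyses fix a matching on the crucial edges, place a fractional matching on the non-crucial edges, and show that vertex loads are concentrated. Concentration to accuracy $\eps$ costs a factor $1/\eps^2$. We avoid it.

\smparagraph{Virtual edges.} We pretend at first that each non-crucial edge $e$ is \emph{virtual}. It earns $q_ew_e$ deterministically, and in return each endpoint must stay unmatched with an extra probability $q_e$. Every vertex must also stay unmatched with probability at least $\eps$. These requirements are enforced by vertex prices. We then remove the virtual mass gradually while adding sampled edges, and re-optimize the prices at every moment. If $u$ and $v$ are unmatched with probabilities $b_u$ and $b_v$, adding $uv$ with probability $dz$ should pay for about $p\,b_ub_v\,dz$ units of virtual mass. As in the random greedy matching process, degree $D$ then leaves about $1/(pD)$ unpaid per vertex.

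\smparagraph{The marginal gain of an edge.} The estimate above needs $u$ and $v$ to be unmatched almost independently. The closest earlier result is the covariance lemma of Behnezhad~\cite{Beh26} for unweighted graphs. It imposes matching probabilities through vertex weights, uses that a local change moves at most two unmatched vertices, and bounds the total covariance by a martingale argument. We use all three ingredients. Weights create a new difficulty, since a huge number of light edges may decide which heavy vertices are unmatched. We show by an exchange argument that, at each weight scale, $u$ and $v$ may be tested on \emph{different} sets of light edges. Only the heavy edges then contribute covariance, and integrating over the scales loses a constant factor.

\smparagraph{The schedule.} The rate $b_ub_v$ depends on the virtual mass that is still present, so the order of removal matters. Simple orders lose factors of $\log(1/\eps)$. To avoid them we also make some crucial edges partly or wholly virtual, and we choose the order by a peeling process and a water-filling process. None of this is part of the algorithm.

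\smparagraph{The lower bound.} A group of $\sigma^2$ independent edges has fluctuations of order $\sigma$. The sign of the fluctuation is a random bit that can steer about $\sigma$ units of matching. We feed $O(\log\sigma)$ such bits into a monotone circuit built from matching gadgets. The circuit selects one induced matching of a Ruzsa--Szemer\'edi graph on about $\sigma$ vertices, and only the selected edges are useful. Each right vertex of this graph is reached through many ports, few of which work. Gaining about $\sigma$ on an optimum of about $\sigma^2$ then requires degree about $\sigma^2$.

\section{Preliminaries}\label{sec:prelim}

\smparagraph{General notation.} Graphs are finite and simple. An \emph{arc} is an ordered pair $(u,v)$ with $uv\in E$. For $r\in\mathbb R^E$ we write $r(v)=\sum_{e\ni v}r_e$, and $t^+=\max\{t,0\}$ for real $t$. For weights $c\in\mathbb R^E$, possibly negative, $\mu_c(F)$ is the largest weight of a matching of $F\subseteq G$, the empty matching included. We write $\mu$ for $\mu_w$.

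A \emph{tie-breaking rule} for $c$ is a vector $\tilde c\in\mathbb R^E$ that gives distinct matchings of $G$ distinct weights and satisfies $\tilde c(M)>\tilde c(M')$ whenever $c(M)>c(M')$. The $\tilde c$-heaviest matching of $F$ is denoted $M_{\tilde c}(F)$. It has $c$-weight $\mu_c(F)$.

\begin{observation}\label{obs:greedy}
Let $\nu_s$ be the largest size of a fractional matching on the edges of $F$ with $c_e\ge s$. Then $\int_0^\infty\nu_s\,ds\le2\mu_c(F)$.
\end{observation}
\begin{proof}
Build a matching $M$ greedily on the positive edges, in order of decreasing weight. For each $s>0$, its edges of weight at least $s$ form a maximal matching among such edges of $F$, so there are at least $\nu_s/2$ of them. Integrate over $s$.
\end{proof}

\smparagraph{The setting.} The realization of $G$ is $\mc G$, and $\mc Q=Q\cap\mc G$. We put $\opt=\E\mu(\mc G)$. For $z\in[0,1]^E$, the random graph $\mc G_z$ contains each edge $e$ independently with probability $z_ep_e$. Fix a deterministic maximum weight matching algorithm $\MM$ and let $q_e=\Pr[e\in\MM(\mc G)]$. Then $q(v)\le1$ for every $v$, and $w\cdot q=\opt$. Edges with $q_e=0$ are never queried, and we delete them from $G$.

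\section{The Algorithm and Basic Definitions}\label{sec:algorithm}

Throughout the proof of Theorem~\ref{thm:main} we set
\[
D=\left\lceil10^4\left(\frac1{\eps p}+\frac1{\eps^2}\right)\right\rceil .
\]

\framedtext{\textbf{Algorithm 1.} Threshold sampling.
\begin{enumerate}[itemsep=1pt,topsep=3pt]
\item For each vertex $v$, let $\tau_v$ be the largest $\tau\ge0$ with $\sum_{e\ni v}\min\{q_e,\tau\}\ge D\tau$.
\item For each edge $e=uv$, let $\tau_e=\max\{\tau_u,\tau_v\}$ and $y_e=\min\{1,q_e/\tau_e\}$, where $y_e=1$ if $\tau_e=0$.
\item Sample each edge $e$ independently with probability $y_e$.
\item Let $Q$ consist of the sampled edges that are among the $2D$ heaviest sampled edges at both endpoints, with ties broken by a fixed order.
\end{enumerate}}

\subsection{A Crucial/Non-crucial Decomposition}

An edge is \emph{crucial} if $q_e>\tau_e$ and \emph{non-crucial} otherwise. Thus $y_e=1$ on crucial edges, and $q_e=y_e\tau_e$ on non-crucial edges.

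\begin{observation}\label{obs:tau}
Every vertex satisfies $\sum_{e\ni v}\min\{q_e,\tau_v\}=D\tau_v$, $\tau_v\le1/D$, and $y(v)\le D$.
\end{observation}
\begin{proof}
The equality follows from the maximality of $\tau_v$, and it gives $D\tau_v\le q(v)\le1$. If $\tau_v>0$, dividing it by $\tau_v$ gives $y(v)\le D$. If $\tau_v=0$, then $v$ has fewer than $D$ edges.
\end{proof}

\subsection{The Marginal Gain Lemma}

For weights $c$ and an edge $uv\in E$, the gain from adding $uv$ to $F$ is
\[
g_{uv}(F)=\mu_c(F+uv)-\mu_c(F)=\bigl(c_{uv}+\mu_c(F-u-v)-\mu_c(F)\bigr)^+ .
\]
The next lemma is the only place where the approximation analysis controls correlations between vertices.

\begin{lemma}[Marginal Gain Lemma]\label{lem:gain}
Let $F$ be a random subgraph of $G$ with independent edges, let $c\in\mathbb R^E$, and let $\tilde c$ be a random tie-breaking rule for $c$, independent of $F$. Let $a_v$ be the probability that $v$ is unmatched in $M_{\tilde c}(F)$. Give each arc a coefficient $\alpha_{uv}\in[0,A]$. With sums taken over arcs:
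\begin{enumerate}[itemsep=2pt,topsep=4pt]
\item $\displaystyle\sum\alpha_{uv}\,\E g_{uv}(F)\ \ge\ \frac12\sum\alpha_{uv}\,c_{uv}^+\,a_ua_v-6A\,\E\mu_c(F)$.
\item If $a_u\ge\eps$ for every $u$ and $\eps\sum_u\alpha_{uv}\le B$ for every $v$, then
\[
\sum\alpha_{uv}\,\E g_{uv}(F)\ \ge\ \frac\eps2\sum\alpha_{uv}\,c_{uv}^+-(6A+4B)\,\E\mu_c(F).
\]
\end{enumerate}
\end{lemma}

\subsection{The Schedule Lemma}

A vector $r$ with $0\le r\le q$ will record the virtual mass on each edge. It requires $v$ to be unmatched with probability
\[
b_v(r)=\eps+(1-\eps)\,r(v).
\]
Since $r(v)\le1$, we have $\max\{\eps,r(v)\}\le b_v(r)\le1$. For $r\le r'$, we say that the \emph{step} from $r$ to $r'$ has \emph{cost} $\lambda$ if
\begin{equation}\label{eq:cost}
r'_e-r_e\ \le\ \frac{\lambda\,y_e}{\eps D}\;b_u(r)\,b_v(r)\qquad\text{for every edge }e=uv .
\end{equation}

\begin{lemma}[Schedule Lemma]\label{lem:schedule}
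There are vectors $0\le r^0\le r^1\le\dots\le r^L\le q$ such that:
\begin{enumerate}[itemsep=2pt,topsep=4pt]
\item The steps from $r^{i-1}$ to $r^i$ have costs $\lambda_i$ with $\sum_i\lambda_i\le2100$.
\item If $e$ is non-crucial, then $r^L_e=q_e$. If $e$ is crucial, then $r^L_e=0$ when $q_e>8/D$, and $r_e^L\ge q_e/2$ when $r^L_e>r^0_e$.
\item $r^0_e\le1/D$ for every $e$. There are numbers $\ell_{uv}\ge0$ on the arcs with $r^0_{uv}=\ell_{uv}+\ell_{vu}$ and $\sum_u\ell_{uv}\le7\eps$ for every $v$.
\end{enumerate}
\end{lemma}

\section{The Analysis via the Two Lemmas}\label{sec:analysis}

\smparagraph{Proof outline for Theorem~\ref{thm:main}.} We define a potential $U(z,r)$ of the sampling probabilities $z$ and the virtual mass $r$. It starts at $(1-\eps)\opt$ or more when $r=r^L$. We then move $r$ down the schedule to $r^0$ and on to $0$, increasing $z$ so that $U$ barely drops. At the end $z\le y$ and $U(z,0)\le\E\mu(\mc G_z)$.

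\subsection{The Potential}

For prices $\pi\in\mathbb R_{\ge0}^V$ let $w^\pi_{uv}=w_{uv}-\pi_u-\pi_v$. Define
\[
f(z,r,\pi)=\E\mu_{w^\pi}(\mc G_z)+\sum_v\pi_v\bigl(1-b_v(r)\bigr)+(1-\eps)\,w\cdot r,
\qquad
U(z,r)=\min_{\pi\ge0}f(z,r,\pi).
\]
Once $\pi_v\ge\max_ew_e$, the function $f$ is nondecreasing in $\pi_v$. So the minimum is attained in the box $[0,\max_ew_e]^V$. Taking $\pi=0$ gives
\begin{equation}\label{eq:end}
U(z,0)\le\E\mu(\mc G_z).
\end{equation}

\begin{claim}\label{cl:start}
If $0\le r\le q$ and $z_e=1-r_e/q_e$ for all $e$, then $U(z,r)\ge(1-\eps)\opt$.
\end{claim}
\begin{proof}
Obtain $\mc G_z$ from $\mc G$ by keeping each edge $e$ with probability $z_e$. Let $M$ be empty with probability $\eps$, and $\MM(\mc G)\cap\mc G_z$ otherwise. Then $\Pr[e\in M]=(1-\eps)(q_e-r_e)$. Hence $v$ is matched with probability at most $(1-\eps)(1-r(v))=1-b_v(r)$. For every $\pi\ge0$ we get
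\[
f(z,r,\pi)\ \ge\ \E\,w(M)+(1-\eps)\,w\cdot r\ =\ (1-\eps)\,w\cdot q. \qedhere
\]
\end{proof}

\begin{claim}\label{cl:prices}
Suppose that $\pi$ minimizes $f(z,r,\cdot)$. There is a random tie-breaking rule $\tilde c$ for $w^\pi$, independent of $\mc G_z$, such that every $v$ is unmatched in $M_{\tilde c}(\mc G_z)$ with probability at least $b_v(r)$.
\end{claim}
\begin{proof}
Each fixed rule gives a vector $a\in[0,1]^V$ of probabilities of being unmatched, and only finitely many vectors arise. Suppose that no convex combination of them dominates $b=b(r)$. By separation, there is $\theta\in\mathbb R^V_{\ge0}$ with $\theta\cdot a<\theta\cdot b$ for all of them. Take $\delta>0$ small, and let $\tilde c$ be a much smaller generic perturbation of $w^{\pi+\delta\theta}$. Then $\tilde c$ is a tie-breaking rule for both $w^\pi$ and $w^{\pi+\delta\theta}$. With $a$ denoting its vector,
\[
f(z,r,\pi+\delta\theta)-f(z,r,\pi)=\delta\sum_v\theta_v\bigl(-(1-a_v)+(1-b_v)\bigr)=\delta\,\theta\cdot(a-b)<0 .
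\]
This contradicts the choice of $\pi$.
\end{proof}

\subsection{Trading Virtual Mass for Sampled Edges}

\begin{lemma}\label{lem:trade}
Let $0\le r'\le r\le q$, and give each arc a coefficient $\alpha_{uv}\in[0,A]$. Let $z\in[0,1]^E$, and suppose that $z'_{uv}=z_{uv}+\frac2p(\alpha_{uv}+\alpha_{vu})$ is at most $1$ for every edge.
\begin{enumerate}[itemsep=2pt,topsep=4pt]
\item If $r_{uv}-r'_{uv}\le(\alpha_{uv}+\alpha_{vu})\,b_u(r')\,b_v(r')$ for every edge, then $U(z',r')\ge U(z,r)-12A\,\opt$.
\item If $r_{uv}-r'_{uv}\le\eps(\alpha_{uv}+\alpha_{vu})$ for every edge, and $\eps\sum_u\alpha_{uv}\le B$ for every $v$, then $U(z',r')\ge U(z,r)-(12A+8B)\,\opt$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $(z(t),r(t))$, $t\in[0,1]$, be the linear interpolation from $(z,r)$ to $(z',r')$. Write $f(t,\pi)$ and $U(t)$ for the corresponding values. Fix $t$ and a minimizer $\pi$ of $f(t,\cdot)$, and put $c=w^\pi$ and $F=\mc G_{z(t)}$. The expectation in $f$ is multilinear in $z$, so
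\begin{align*}
\partial_tf(t,\pi)&=\sum_e(z'_e-z_e)\,p_e\,\E\bigl[\mu_c(F+e)-\mu_c(F-e)\bigr]-(1-\eps)\sum_e(r_e-r'_e)\,c_e\\
&\ge2\sum_{(u,v)}\alpha_{uv}\,\E g_{uv}(F)-\sum_e(r_e-r'_e)\,c_e^+ .
\end{align*}
Here we used $p_e\ge p$ and $\mu_c(F-e)\le\mu_c(F)$.

Apply Lemma~\ref{lem:gain} with the rule from Claim~\ref{cl:prices}. We have $a_v\ge b_v(r(t))\ge b_v(r')\ge\eps$, and $\E\mu_c(F)\le\opt$ because $\pi\ge0$. Under either hypothesis, the corresponding part of Lemma~\ref{lem:gain} cancels the last sum. Thus $\partial_tf(t,\pi)\ge-\Lambda$, where $\Lambda=12A\,\opt$ in part~1 and $\Lambda=(12A+8B)\,\opt$ in part~2.

Finally, $f$ is a polynomial in $t$ whose coefficients are bounded for $\pi$ in the box. If $\pi$ is a minimizer at time $t$ that lies in the box, then for $0<h\le t$,
\[
U(t-h)\le f(t-h,\pi)\le U(t)+\Lambda h+O(h^2),
\]
with a constant independent of $t$. Sum this over a partition of $[0,1]$ and let $h\to0$.
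\end{proof}

\subsection{Running the Schedule}

Take the vectors of Lemma~\ref{lem:schedule}. For $e=uv$ put
\[
\alpha^i_e=\frac{r^i_e-r^{i-1}_e}{b_u(r^{i-1})\,b_v(r^{i-1})}\le\frac{\lambda_iy_e}{\eps D},
\qquad
z^*_e=1-\frac{r^L_e}{q_e}+\frac2p\Bigl(\sum_{i=1}^L\alpha^i_e+\frac{r^0_e}{\eps}\Bigr).
\]

\begin{claim}\label{cl:capacity}
$z^*_e\le y_e$ for every edge $e$.
\end{claim}
\begin{proof}
If $e$ is non-crucial, then $r^L_e=q_e$ and $r^0_e\le q_e=y_e\tau_e\le y_e/D$. So $z^*_e\le4202\,y_e/(\eps pD)\le y_e$.

If $e$ is crucial, let $\phi=r^L_e/q_e$. Part~2 of Lemma~\ref{lem:schedule} gives $r^0_e\le r_e^L\le8\phi/D$. It also shows that $\sum_i\alpha^i_e=0$ unless $\phi\ge1/2$, so $\sum_i\alpha^i_e\le4200\,\phi/(\eps D)$. Hence $z^*_e\le1-\phi+8416\,\phi/(\eps pD)\le1=y_e$.
\end{proof}

\begin{lemma}\label{lem:sampled}
$\E\mu(\mc G_y)\ge(1-60\eps)\opt$.
\end{lemma}
\begin{proof}
Start from $r=r^L$ and $z_e=1-r^L_e/q_e$, where $U\ge(1-\eps)\opt$ by Claim~\ref{cl:start}. For $i=L,\dots,1$, move from $r^i$ to $r^{i-1}$ by part~1 of Lemma~\ref{lem:trade}, placing $\alpha^i_e$ on one of the two arcs of $e$. Then move from $r^0$ to $0$ by part~2, with $\alpha_{uv}=\ell_{uv}/\eps$, $A=1/(\eps D)$, and $B=7\eps$. The vector $z$ increases to $z^*$, so it stays in $[0,1]^E$ by Claim~\ref{cl:capacity}. The total decrease of $U$ is at most
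\[
\Bigl(\frac{12\cdot2100+12}{\eps D}+56\eps\Bigr)\opt\ \le\ 59\eps\,\opt,
\]
because $D\ge10^4/\eps^2$. By~\eqref{eq:end} and Claim~\ref{cl:capacity}, $\E\mu(\mc G_y)\ge\E\mu(\mc G_{z^*})\ge(1-60\eps)\opt$.
\end{proof}

The realized edges among those sampled in Line~3 are distributed as $\mc G_y$. Line~4 loses little, as we show in Section~\ref{sec:deferred}.

\begin{claim}\label{cl:truncate}
The output of Algorithm~1 satisfies $\E\mu(\mc Q)\ge\E\mu(\mc G_y)-\eps\,\opt$.
\end{claim}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The graph $Q$ always has maximum degree at most $2D$. By Lemma~\ref{lem:sampled} and Claim~\ref{cl:truncate}, $\E\mu(\mc Q)\ge(1-61\eps)\opt$. Some fixed outcome of the sampling does at least as well. Now rescale $\eps$. The running time is treated in Section~\ref{sec:deferred}.
\end{proof}

\section{Proof of the Marginal Gain Lemma}\label{sec:gain}

Fix a scale $s>0$. Call an edge \emph{heavy} if $c_e\ge s$ and \emph{light} otherwise, and let $H_s$ be the set of heavy edges. We prove an inequality at scale $s$ and then integrate it.

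\subsection{Exchanging the Light Edges}

\begin{claim}\label{cl:exchange}
Let $F,F'\subseteq G$ have the same heavy edges, and let $M,M'$ be maximum $c$-weight matchings of $F,F'$. Among the pairs $(u,v)$ of distinct vertices with $u$ unmatched in $M$ and $v$ unmatched in $M'$, all but at most $2|M\cap H_s|$ satisfy
\[
\mu_c(F-u-v)\ge\mu_c(F)-s .
\]
\end{claim}
\begin{proof}
If $v$ is unmatched in $M$, then $M$ itself avoids $u$ and $v$. Otherwise the component of $v$ in $M\triangle M'$ is a path $P$ that starts at $v$ with an edge of $M$.

Suppose first that all edges of $P$ are heavy. Then $M\triangle P$ and $M'\triangle P$ are matchings of $F$ and $F'$. The optimality of $M'$ gives $c(M\triangle P)\ge c(M)$. The matching $M\triangle P$ avoids $v$, and it avoids $u$ unless $u$ is the other end of $P$. In that exceptional case $v$ is covered by a heavy edge of $M$ and determines $u$. So there are at most $2|M\cap H_s|$ exceptional pairs.

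Otherwise let $e$ be the first light edge of $P$, and let $P_0$ be the part of $P$ before it, possibly empty. Put
\[
M_1=(M\triangle P_0)\setminus\{e\},\qquad M_1'=(M'\triangle P_0)\setminus\{e\}.
\]
These are matchings of $F$ and $F'$, and $c(M_1)+c(M_1')=c(M)+c(M')-c_e$. Since $c(M_1')\le c(M')$, we get $c(M_1)\ge c(M)-s$. The matching $M_1$ avoids $v$. It covers only vertices covered by $M$, so it avoids $u$ too.
\end{proof}

\subsection{The Covariance of the Heavy Edges}

Return to the random graph $F$, and let $M=M_{\tilde c}(F)$. We consider two choices of $F'$:
\begin{enumerate}[label=(\roman*),itemsep=0pt,topsep=4pt]
\item $F'$ is obtained from $F$ by resampling all light edges;
\item $F'=F\cap H_s$.
\end{enumerate}
In both cases let $M'=M_{\tilde c'}(F')$, where $\tilde c'$ is an independent copy of $\tilde c$. Let $J_v$ and $J'_v$ indicate that $v$ is unmatched in $M$ and in $M'$, and put $a'_v=\E J'_v$. The following is the martingale argument of~\cite{Beh26}, applied to the heavy edges only.

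\begin{claim}\label{cl:cov}
$\sum_{u,v}|\Cov(J_u,J'_v)|\le4\,\E|M\cap H_s|$.
\end{claim}
\begin{proof}
Fix a tie-breaking rule, a graph $F_0$, and an edge $e$. The optimal matchings of $F_0+e$ and $F_0-e$ coincide unless the former contains $e$. In that case their symmetric difference is a single path or cycle, since switching a component without $e$ would improve one of them. So their sets of unmatched vertices differ in at most two vertices.

List the heavy edges as $e_1,\dots,e_k$. Let $\omega_i$ indicate $e_i\in F$, and let $\rho_i=\E\omega_i$; edges with $\rho_i\in\{0,1\}$ can be omitted. Define
\[
\delta_i=\E[J\mid\omega_{<i},\omega_i=1]-\E[J\mid\omega_{<i},\omega_i=0]\in\mathbb R^V,
\]
and define $\delta_i'$ from $J'$ in the same way. By the first paragraph, $\|\delta'_i\|_1\le2$ always, and $\E\|\delta_i\|_1\le2\Pr[e_i\in M\mid\omega_i=1]$.

The vectors $J$ and $J'$ are independent given $\omega$. The Doob martingales of $\E[J\mid\omega]$ and $\E[J'\mid\omega]$ have differences $(\omega_i-\rho_i)\delta_i$ and $(\omega_i-\rho_i)\delta'_i$. Therefore $\Cov(J_u,J'_v)=\sum_i\rho_i(1-\rho_i)\,\E[\delta_{i,u}\delta'_{i,v}]$, and
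\[
\sum_{u,v}|\Cov(J_u,J'_v)|\le\sum_i\rho_i\,\E\bigl[\|\delta_i\|_1\|\delta'_i\|_1\bigr]\le4\sum_i\Pr[e_i\in M]. \qedhere
\]
\end{proof}

\subsection{Integrating over the Scales}

\begin{proof}[Proof of Lemma~\ref{lem:gain}]
Suppose that $c_{uv}>2s$, that $J_uJ'_v=1$, and that $(u,v)$ is not exceptional in Claim~\ref{cl:exchange}. Then $g_{uv}(F)\ge c_{uv}-s>s$. Take expectations and apply Claim~\ref{cl:cov}. For either choice of $F'$ we obtain
\begin{equation}\label{eq:scale}
\sum_{(u,v)}\alpha_{uv}\Pr[g_{uv}(F)>s]\ \ge\sum_{(u,v):\,c_{uv}>2s}\alpha_{uv}\,a_ua'_v-6A\,\E|M\cap H_s| .
\end{equation}
We integrate over $s>0$. The left side gives $\sum\alpha_{uv}\E g_{uv}(F)$. Since $M$ has no negative edge, $\int_0^\infty|M\cap H_s|\,ds=\mu_c(F)$.

For part~1 use choice~(i). Then $a'_v=a_v$, and the condition $c_{uv}>2s$ holds on an interval of length $c^+_{uv}/2$.

For part~2 use choice~(ii). The sum on the right of~\eqref{eq:scale} is at least
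\[
\eps\sum_{c_{uv}>2s}\alpha_{uv}-B\sum_v(1-a'_v)\ =\ \eps\sum_{c_{uv}>2s}\alpha_{uv}-2B\,\E|M'| .
\]
Here $M'$ is a matching of $F\cap H_s$. So $\int_0^\infty\E|M'|\,ds\le2\,\E\mu_c(F)$ by Observation~\ref{obs:greedy}.
\end{proof}

\section{Proof of the Schedule Lemma}\label{sec:schedule}

\subsection{Overview of the Construction}

The proof is deterministic and does not involve the weights. We first build a middle vector $x$ in which every vertex $u$ has load $\Omega(D\tau_u)$. A vertex that lacks non-crucial mass must borrow this load from its crucial edges. Each borrowed piece is either \emph{parked}, and then belongs to $r^0$, or is raised until it makes up half of its edge. We then connect $x$ upward to $r^L$ and downward to $r^0$. In the main steps of both parts, the loads at the two ends of a changing edge grow geometrically, which makes the costs summable.

\subsection{The Middle Vector}\label{sec:middle}

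Call $u$ \emph{needy} if $\tau_u>0$ and $u$ has at least $D/2$ crucial edges. A needy vertex $u$ creates a \emph{request} $(u,v)$ of \emph{size} $\tau_u/2$ for every crucial edge $uv$ with $q_{uv}\le8/D$. At most $D/8$ edges at $u$ have $q_e>8/D$, so $u$ creates at least $3D/8$ requests. For $k\ge1$, the request $(u,v)$ is \emph{$k$-tall} if $2^{k-1}\tau_u<q_{uv}$.

All requests are initially \emph{active}. Apply the following rules as long as one of them applies to some vertex and some $k\ge1$.
\begin{itemize}[itemsep=1pt,topsep=4pt]
\item If the number of active $k$-tall requests leaving $u$ is positive but less than $2^{-k/4}D/48$, \emph{discard} them.
\item If the total size of the active $k$-tall requests entering $v$ is positive but less than $2^{-k/4}\eps$, \emph{park} them.
\end{itemize}
Discarded and parked requests are no longer active. Each rule applies at most once to a given vertex and $k$, and $\sum_{k\ge1}2^{-k/4}<6$. So each needy vertex loses at most $D/8$ of its requests by discarding, and
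\begin{equation}\label{eq:parked}
\text{the parked requests entering any vertex have total size at most }6\eps .
\end{equation}
From now on, ``active'' refers to the end of this process.

Let $x^{\mathrm P}_e$ be the total size of the parked requests on $e$. Let $x^{\mathrm M}_e=q_e$ if $e$ is non-crucial, and otherwise let it be the total size of the active requests on $e$. Put $x=x^{\mathrm P}+x^{\mathrm M}$, $X_u=x(u)$, and $X_{uv}=\max\{X_u,X_v\}$.

\begin{claim}\label{cl:middle}
For all $e$ and $u$ we have $x_e\le\min\{q_e,\tau_e\}=y_e\tau_e$ and $X_u\ge D\tau_u/8$. Consequently $x_e\le8y_eX_e/D$.
\end{claim}
\begin{proof}
On a non-crucial edge, $x_e=q_e\le\tau_e$. On a crucial edge $uv$, $x_e\le(\tau_u+\tau_v)/2\le\tau_e<q_e$. A needy vertex keeps at least $D/4$ requests of size $\tau_u/2$. If $u$ is not needy, its crucial edges contribute at most $D\tau_u/2$ to the equality in Observation~\ref{obs:tau}. Its non-crucial edges therefore have mass at least $D\tau_u/2$.
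\end{proof}

\subsection{From the Middle Vector Upward}\label{sec:up}

Start from $x$. In step $k=1,2,\dots$, raise the contribution of each active request $(u,v)$ to $\frac12\min\{2^k\tau_u,\,q_{uv}\}$. This stops changing after finitely many steps, and we call the result $r^L$. Each request contributes at most half of its edge, so $r^L\le q$.

A request $(u,v)$ changes in step $k$ only if it is active and $k$-tall, and it then grows by at most $2^{k-1}\tau_u/2$. Just before this step, every active $k$-tall request contributes $2^{k-1}$ times its size. Since neither rule of Section~\ref{sec:middle} applies, at that moment
\[
b_u\ge\frac{2^{-k/4}D}{48}\cdot\frac{2^{k-1}\tau_u}{2},\qquad b_v\ge2^{k-1}\cdot2^{-k/4}\eps .
\]
The increase of the request is thus at most $96\cdot2^{-k/2}\,b_ub_v/(\eps D)$. An edge carries at most two requests, and $y_e=1$ on crucial edges. So step $k$ has cost $192\cdot2^{-k/2}$, and the total cost is less than $464$.

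\subsection{From the Bottom to the Middle Vector}\label{sec:down}

All vectors in this subsection have the form $x^{\mathrm P}+m$ with $0\le m\le x^{\mathrm M}$. We call $m$ the \emph{movable part}. A step from $r$ to $r'$ has \emph{rate} $\rho$ if every edge $e=uv$ that changes satisfies
\[
r'_e-r_e\le\rho\,\frac{x^{\mathrm M}_e}{\eps X_e}\;b_u(r)\,b_v(r).
\]
By Claim~\ref{cl:middle}, a step of rate $\rho$ has cost $8\rho$.

Call $u$ \emph{secure} in $r$ if $b_u(r)\ge X_u/6$. Our aim is to make every vertex secure. A vertex with $X_u\le\eps$ or $x^{\mathrm P}(u)\ge X_u/3$ is always secure. Any other vertex $u$ is a \emph{center} if the edges $uv$ with $X_v\le2X_u$ have $x^{\mathrm M}$-mass at least $X_u/3$, and a \emph{satellite} otherwise. For a satellite $u$, the edges $uv$ with $X_v>2X_u$ have $x^{\mathrm M}$-mass at least $X_u/3$.

\smparagraph{The bottom vector.} A \emph{spoke} is an arc $(u,v)$ such that $u$ is a center and $X_v\le2X_u$. Its \emph{mass} is $x^{\mathrm M}_{uv}$. Let time $t$ run from $0$ to $1$. Each spoke has load $t\,x^{\mathrm M}_{uv}$ until it is stopped, after which its load stays fixed. Spokes are stopped in two ways.
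\begin{itemize}[itemsep=1pt,topsep=4pt]
\item When the total load of the spokes entering $v$ reaches $\eps$, the vertex $v$ becomes \emph{full} and these spokes stop. Call this time $S_v$.
\item When at least half of the mass of the spokes leaving $u$ is on spokes entering full vertices, all spokes leaving $u$ stop. Call this time $T_u$.
\end{itemize}
Set $S_v=1$ or $T_u=1$ if the event does not occur before time $1$. The final load of $(u,v)$ is $x^{\mathrm M}_{uv}\min\{T_u,S_v\}$. The process has two properties.
\begin{enumerate}[label=(\alph*),itemsep=1pt,topsep=4pt]
\item The final load entering $v$ is at most $\eps$, with equality if $S_v<1$.
\item For a center $u$, the spokes $(u,v)$ with $S_v\ge T_u$ have mass at least $X_u/6$. So do those with $S_v\le T_u$.
\end{enumerate}
For~(b), the spokes with $S_v<T_u$ carry less than half of the mass, or $u$ would have stopped earlier. Those with $S_v\le T_u$ carry at least half, by definition if $T_u<1$ and trivially if $T_u=1$.

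While we work with spokes, the movable part on an edge is the largest load of a spoke on it, and $0$ if there is none. Let $r^0$ be the vector given by the final loads.

\smparagraph{Securing the centers.} In step $k=0,1,2,\dots$, raise the load of each spoke $(u,v)$ to
\begin{equation}\label{eq:spoke}
x^{\mathrm M}_{uv}\,T_u\min\Bigl\{2^k,\frac1{\max\{T_u,S_v\}}\Bigr\}\ \le\ x^{\mathrm M}_{uv}.
\end{equation}
Recall that $X_{uv}\le2X_u$ for a spoke. Before step $0$ we have $b_u\ge T_uX_u/6$ by~(b), and $b_v\ge\eps$. The spoke grows by at most $T_ux^{\mathrm M}_{uv}$, so step $0$ has rate $12$.

Suppose that $(u,v)$ changes in step $k\ge1$. Then $2^{k-1}<1/T_u$ and $2^{k-1}<1/S_v$, and in particular $S_v<1$. Consider the loads just before the step. Each spoke $(u,v')$ with $S_{v'}\le T_u$ has load $2^{k-1}T_u\,x^{\mathrm M}_{uv'}$, so $b_u\ge2^{k-1}T_uX_u/6$ by~(b). Each spoke $(u',v)$ has load
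\[
x^{\mathrm M}_{u'v}\min\Bigl\{2^{k-1}T_{u'},\ \frac{\min\{T_{u'},S_v\}}{S_v}\Bigr\}\ \ge\ 2^{k-1}x^{\mathrm M}_{u'v}\min\{T_{u'},S_v\},
\]
so $b_v\ge2^{k-1}\eps$ by~(a). The spoke $(u,v)$ grows by at most $2^{k-1}T_ux^{\mathrm M}_{uv}$. Hence step $k$ has rate $24\cdot2^{-k}$.

These rates sum to at most $48$, and~\eqref{eq:spoke} stops changing after finitely many steps. Every spoke with $S_v\le T_u$ then carries its full mass, so all centers are secure by~(b).

\smparagraph{Securing the satellites.} A satellite $u$ has \emph{level} $i\ge0$ if $2^i\eps<X_u\le2^{i+1}\eps$. Process the levels in decreasing order. At level $i$, perform steps $k=0,\dots,i$. Step $k$ raises the movable part to at least $2^{k-i}x^{\mathrm M}_{uv}$ on every edge $uv$ such that $u$ is a satellite of level $i$ and $X_v>2X_u$.

Such a vertex $v$ is already secure, since if it is a satellite then its level exceeds $i$. So $b_v\ge X_{uv}/6$. Before step $k$ we also have $b_u\ge2^k\eps/6$. This is clear for $k=0$, and for $k\ge1$ it follows from $b_u\ge2^{k-1-i}X_u/3$. Each step at level $i$ therefore has rate $36\cdot2^{-i}$, and after step $i$ the satellites of level $i$ are secure. The rates sum to at most $36\sum_{i\ge0}(i+1)2^{-i}=144$.

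\smparagraph{The last step.} Now every vertex is secure, so $b_ub_v\ge\eps X_{uv}/6$ on every edge. One step of rate $6$ reaches $x$.

\begin{proof}[Proof of Lemma~\ref{lem:schedule}]
Concatenate the steps of Section~\ref{sec:down} and those of Section~\ref{sec:up}. The total cost is at most $8(48+144+6)+464\le2100$.

Non-crucial edges have $r^L_e=x_e=q_e$. Crucial edges with $q_e>8/D$ carry no request. A crucial edge that changes in some step carries an active request, which ends at $q_e/2$. This proves part~2.

For part~3, $r^0_e\le x_e\le\tau_e\le1/D$. Assign each parked request to its own arc, and assign the movable part of $r^0_e$ to the arc of a spoke that attains it. By~\eqref{eq:parked} and~(a), the arcs entering a vertex receive at most $7\eps$ in total.
\end{proof}

\section{The Lower Bound}\label{sec:lower}

In this section all weights are $1$, all edges have probability $p\le1/2$, and $\Delta$ denotes the maximum degree of $Q$. A \emph{leaf} is a private neighbor of degree one. A vertex with a realized edge to a leaf may be assumed to be matched to a leaf.

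\subsection{The First Term}

\begin{proof}[Proof of Theorem~\ref{thm:lower}, part 1]
Let $m$ be the largest integer with $a=(1-p)^m\ge4\eps$, so that $a<8\eps$. Take a set $B$ of $n$ vertices with $m$ leaves each. Join $B$ completely to a set $A$ of $k=\lfloor an/2\rfloor$ further vertices, and let $n\to\infty$. Call a vertex of $B$ \emph{bare} if none of its leaf edges is realized. With high probability there are at least $0.9an$ bare vertices, and $A$ can be matched greedily into them. Hence $(1-a)n+(1-o(1))k\le\opt\le n$.

In expectation, $Q$ has at most $k\Delta pa$ realized edges between $A$ and bare vertices. If $\Delta\le1/(32\eps p)$, this gives $\E\mu(\mc Q)\le(1-a)n+k/4$. The loss is then at least $(3/8-o(1))an>\eps\,\opt$.
\end{proof}

The rest of the section proves part~2. Fix an integer $d>\max\{23/\delta,1\}$, and put $N=\lfloor\eps^{-1/(d+11)}\rfloor$ and $K=3N$. Asymptotic notation refers to $N\to\infty$ with $d$ fixed, uniformly in $p$. We show that $\Delta>N^{2d-1}$ is necessary. This suffices, because $(2d-1)/(d+11)>2-\delta$. If $p<N^{-d}$, the bound follows from part~1. So we assume $p\ge N^{-d}$.

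\subsection{Networks and Their Matchings}

Let $\beta=1-(1-p)^{\lfloor1/p\rfloor}$, which lies in $[1/4,3/4]$. A \emph{network} has \emph{nodes}, joined by undirected \emph{links} with positive integer strengths $\kappa_{xx'}$. Each node $x$ has an integer \emph{bias} $h^0_x$ and $m_x\ge0$ \emph{coins}. Its \emph{field} is $h_x=h_x^0+Y_x$, where the variables $Y_x\sim\mathrm{Bin}(m_x,\beta)$ are independent. For a set $S$ of nodes let
\[
\ex(S)=\sum_{x\in S}h_x-\sum_{x\in S,\ x'\notin S}\kappa_{xx'} .
\]
We identify $S$ with the signs $\sigma_x=+1$ for $x\in S$ and $\sigma_x=-1$ otherwise. Changing $\sigma_x$ from $-1$ to $+1$ increases $\ex$ by the \emph{local field} $h_x+\sum_{x'}\kappa_{xx'}\sigma_{x'}$.

We turn a network into a bipartite graph. Let $t=\lceil p^{-1}\log^2N\rceil$, and let $\kappa_x$ be the total strength of the links at $x$.
\begin{itemize}[itemsep=1pt,topsep=4pt]
\item Node $x$ gets a \emph{pool} $R_x$ of $t+m_x+\kappa_x+|h_x^0|$ right vertices. It also gets a set $L_x$ of $|R_x|-\kappa_x+h_x^0$ left vertices, joined to all of $R_x$.
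\item A link $xx'$ gets $2\kappa_{xx'}$ left vertices, each joined to all of $R_x\cup R_{x'}$.
\item In $R_x$, exactly $m_x$ vertices get $\lfloor1/p\rfloor$ leaves each. The number of them with a realized leaf edge is $Y_x$.
\end{itemize}
Given the realization of the leaf edges, let $G_0$ be obtained by deleting all leaves and all right vertices with a realized leaf edge. All other edges are kept in $G_0$, whether realized or not. Let $n_L$ be the number of left vertices of $G_0$.

Every neighborhood of a left vertex of $G_0$ is a union of pools. The left vertices whose neighborhoods lie within the pools of $S$ outnumber the vertices in these pools by exactly $\ex(S)$. The deficiency form of Hall's theorem gives
\begin{equation}\label{eq:hall}
\mu(G_0)=n_L-\max_S\ex(S).
\end{equation}

\subsection{The Construction}

\smparagraph{The Ruzsa--Szemer\'edi graph.} By Behrend's theorem~\cite{Behrend46}, there is a set $A\subseteq[N]$ of size $N^{1-o(1)}$ with no nontrivial three-term arithmetic progression. Following~\cite{RS78}, let $H$ be the bipartite graph with sides contained in $[2N]$ and $[3N]$ that is the union of the matchings
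\[
M_j=\{(j+a,\,j+2a):a\in A\},\qquad j\in[N].
\]
These matchings are edge-disjoint. They are also induced: if $(j+a,j+2b)=(k+c,k+2c)$ with $a,b,c\in A$, then $a+c=2b$, so $a=b=c$. Each side of $H$ has at most $K$ vertices.

Let $m$ be the least integer with $\binom m{\lfloor m/2\rfloor}\ge N$. Then $m=O(\log N)$ and $N\le2^m\le2mN$. Fix distinct \emph{codewords} $Z_1,\dots,Z_N\subseteq[m]$ of size $\lfloor m/2\rfloor$.

\smparagraph{The network.} An AND gate of strength $\kappa$ with $k$ inputs is a node with bias $-(k-1)\kappa$ and a link of strength $\kappa$ to each input. An OR gate has bias $+(k-1)\kappa$ instead. Gates have no coins. Read $+1$ as true. The bias and the input links then contribute at least $\kappa$ to the local field when the gate's value is true, and at most $-\kappa$ when it is false.

The network has $d$ \emph{blocks}, each with the following three layers.
\begin{enumerate}[itemsep=1pt,topsep=4pt]
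\item There are $m$ \emph{bits}, each with $W=K^{2d+8}$ coins and bias $-\lfloor\beta W\rfloor$.
\item For each $j\in[N]$ there are two gates of strength $K^{d+2}$. The gate $\mathsf{and}_j$ is the AND of the bits in $Z_j$. The gate $\mathsf{or}_j$ is the OR of the bits outside $Z_j$.
\item For each vertex of $H$ there is a gate of strength $K^{d+1}$. For a left vertex $u$, it is the OR of the gates $\mathsf{and}_j$ with $u\in V(M_j)$. For a right vertex $v$, it is the AND of the gates $\mathsf{or}_j$ with $v\in V(M_j)$.
\end{enumerate}
Two more layers combine the blocks.
\begin{enumerate}[itemsep=1pt,topsep=4pt,start=4]
\item For each $d$-tuple $\mathbf u$ of left vertices of $H$ there is an AND gate of strength $K$. Its $i$-th input is the gate of $u_i$ in block $i$. For each $d$-tuple $\mathbf v$ of right vertices there is an OR gate of strength $K$, with inputs chosen in the same way.
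\item Let $m'\ge0$ be the least integer with $\gamma=(1-\beta)^{m'}\le1/(pN^d)$, and let $\Pi=\lceil1/\gamma\rceil$. Then $\Pi\le5pN^d$ and $m'=O(\log N)$. Each right tuple $\mathbf v$ has $\Pi$ \emph{ports}. A port has bias $0$, has $m'$ coins, and is linked to $\mathbf v$ with strength $1$. We lower the bias of $\mathbf v$ by $\Pi$.
\end{enumerate}
A port $P$ is \emph{open} if $Y_P=0$. This has probability $\gamma$.

\smparagraph{The graph.} Take the bipartite graph of this network, and choose a vertex $o_{\mathbf u}\in L_{\mathbf u}$ for each left tuple. Call $\mathbf u$ and $\mathbf v$ \emph{adjacent} if $u_iv_i\in E(H)$ for all $i$. For every adjacent pair and every port $P$ of $\mathbf v$, add \emph{cross edges} from $o_{\mathbf u}$ to all of $R_P$. This defines $G$. Cross edges are not included in $G_0$.

The pools of the bits contain $O(N^{2d+8}\log N)$ vertices in total. There are $O(N^d)$ gates, and $t=O(N^d\log^2N)$, so the pools of the gates contain $O(N^{2d}\log^2N+N^{d+4})$ vertices. The pools of the ports contain at most $K^d\Pi(t+m'+1)=O(N^{2d}\log^2N)$ vertices. Hence
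\begin{equation}\label{eq:size}
\opt\le\sum_x|R_x|\le N^{2d+9}.
\end{equation}

\subsection{The Analysis}

Call a realization \emph{regular} if every bit $x$ has $|h_x|\ge K^{d+3}$ and every right tuple has at most $N$ open ports. The field of a bit has standard deviation $\Theta(K^{d+4})$. By the Berry--Esseen theorem, each of the events $h_x\ge K^{d+3}$ and $h_x\le-K^{d+3}$ has probability $\frac12\pm O(1/N)$. A right tuple has $\gamma\Pi\le2$ open ports in expectation, and more than $N$ with probability at most $2^N/N!$. So a realization is irregular with probability $O(N^{-1}\log N)$.

In a regular realization, define $S^*$ as follows. A bit takes the sign of its field, and a gate takes its Boolean value. An open port takes the sign of its tuple, and a closed port takes the sign $+1$.

\begin{claim}\label{cl:pinned}
In a regular realization, every $S$ satisfies $\ex(S)\le\ex(S^*)-k(S)$. Here $k(S)$ is the number of gates and open ports at which $S$ and $S^*$ differ.
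\end{claim}
\begin{proof}
Change $S$ to $S^*$ one node at a time: first the closed ports, then layers 1 to 4 in order, then the open ports. A closed port has local field at least $1-1=0$, so changing it loses nothing.

The links from a node of layer 1, 2, or 3 to the next layer have total strength at most $NK^{d+2}$, $NK^{d+1}$, or $K^d$, respectively. These are less than the margins $K^{d+3}$, $K^{d+2}$, and $K^{d+1}$ provided by the node's field or by its inputs, which are already correct. For a right tuple, the ports and the bias correction $-\Pi$ together contribute between $-2N$ and $0$, against a margin of $K=3N$. A left tuple has no further links. So every change in layers 1 to 4 gains at least $1$. Finally, the local field of an open port is the sign of its tuple, so changing it gains $1$.
\end{proof}

Call an adjacent pair $(\mathbf u,\mathbf v)$ \emph{live} if $\mathbf u\in S^*$ and $\mathbf v\notin S^*$.

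\begin{claim}\label{cl:live}
Let $u_iv_i\in M_{j_i}$ for $i\in[d]$. Then $(\mathbf u,\mathbf v)$ is live if and only if, for every $i$, the set of positive bits in block $i$ is $Z_{j_i}$.
\end{claim}
\begin{proof}
The pair is live exactly when, in every block $i$, the gate of $u_i$ is true and the gate of $v_i$ is false. Let $Z$ be the set of positive bits in block $i$. The condition says that $Z_j\subseteq Z\subseteq Z_{j'}$ for some $j,j'$ with $u_i\in V(M_j)$ and $v_i\in V(M_{j'})$. Codewords have equal size, so $j=j'$ and $Z=Z_j$. As $M_j$ is induced, $j=j_i$. The converse is immediate.
\end{proof}

Let $\mu_0=\E[\sum_xY_x+\mu(G_0)]$. We compare both $\opt$ and $\E\mu(\mc Q)$ with $\mu_0$.

\begin{claim}\label{cl:optlarge}
$\opt\ge\mu_0+N^{d-o(1)}$.
\end{claim}
\begin{proof}
With probability $(1\pm o(1))(N2^{-m})^d=N^{-o(1)}$, every bit has $|h_x|\ge K^{d+3}$ and the positive bits of each block form a codeword. In that case, by Claim~\ref{cl:live}, the live pairs form a matching of $|A|^d$ pairs. Independently of the bits, each right tuple has an open port with probability at least $1-1/e$.

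In a regular realization, choose one open port $P_i$ for each live pair $(\mathbf u_i,\mathbf v_i)$ that has one. Let $k$ be the number of choices, and put $k=0$ in irregular realizations. Then $\E k\ge N^{d-o(1)}$.

Let $G_1$ be $G_0$ together with the cross edges from $o_{\mathbf u_i}$ to $R_{P_i}$ for $i\le k$. Formula~\eqref{eq:hall} holds for $G_1$ with $\ex(S)$ replaced by $\ex(S)-|\{i:\mathbf u_i\in S,\ P_i\notin S\}|$. For each $i$, either $i$ is counted here or $S$ differs from $S^*$ at $\mathbf u_i$ or $P_i$. The nodes $\mathbf u_i,P_i$ are all distinct, so Claim~\ref{cl:pinned} gives $\mu(G_1)\ge\mu(G_0)+k$.

It remains to realize a maximum matching of $G_1$. Fix one, as a function of the leaf edges only. The left vertices that it matches into a pool are joined to the whole pool. That pool has $n$ remaining vertices, where $t\le n\le N^{2d+9}$. By Hall's theorem and a union bound, the realized edges fail to match those left vertices into the pool with probability at most
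\[
2\sum_{j\ge1}\bigl(n^2e^{-pn/2}\bigr)^j=N^{-\omega(1)},
\]
since $pn\ge\log^2N$. By~\eqref{eq:size}, the expected loss from such failures is $o(1)$.
\end{proof}

\begin{claim}\label{cl:qsmall}
$\E\mu(\mc Q)\le\mu_0+O(\Delta N^{-d})+O(N^{d-1}\log N)$.
\end{claim}
\begin{proof}
Assume in favor of $Q$ that it contains all edges other than cross edges, and that all of these except the leaf edges are realized. There are at most $K^d$ vertices $o_{\mathbf u}$. So the cross edges add at most $K^d$ to the matching, and irregular realizations contribute $O(N^{d-1}\log N)$ in expectation.

In a regular realization, $S^*$ attains the maximum in~\eqref{eq:hall}. A cross edge from $o_{\mathbf u}$ to $R_P$ enlarges the neighborhood of the corresponding Hall set only if $\mathbf u\in S^*$ and $P\notin S^*$, and then by at most one vertex. For this to happen, the edge must be realized, $P$ must be open, and the bits must spell the $d$ codewords given by Claim~\ref{cl:live}. These three events are independent. Their joint probability is at most $p\cdot\gamma\cdot2\cdot2^{-md}\le2N^{-2d}$. Finally, $Q$ has at most $\Delta K^d$ cross edges.
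\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}, part 2]
Suppose that $\Delta\le N^{2d-1}$. Claims~\ref{cl:optlarge} and~\ref{cl:qsmall} give $\opt-\E\mu(\mc Q)\ge N^{d-1}$ for large $N$. By~\eqref{eq:size}, $\eps\,\opt\le N^{-d-11}N^{2d+9}=N^{d-2}$. So $Q$ is not a $(1-\eps)$-approximation.
\end{proof}

\section{Deferred Proofs}\label{sec:deferred}

\begin{proof}[Proof of Claim~\ref{cl:truncate}]
Let $n_v(s)$ be the number of sampled edges at $v$ with weight at least $s$. A matching loses at most one edge because of $v$. That edge weighs no more than the $(2D+1)$-th heaviest sampled edge at $v$, whose weight is $\int_0^\infty\mathbf 1[n_v(s)>2D]\,ds$.

The variable $n_v(s)$ is a sum of independent indicators with mean at most $D$. By Chebyshev's inequality, $\Pr[n_v(s)>2D]\le\E n_v(s)/D^2$. So the expected loss is at most $2\,w\cdot y/D^2$. Since $y/D$ is a fractional matching, Observation~\ref{obs:greedy} gives $w\cdot y\le2D\,\mu(G)\le2D\,\opt/p$. The loss is therefore at most $4\,\opt/(pD)\le\eps\,\opt$.
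\end{proof}

\smparagraph{The running time.} Let $n=|V|$. If $D\ge n$, return $G$. Otherwise $1/(\eps p)\le n$. From $\mathrm{poly}(n)$ simulated realizations we can estimate every $q_e$ to within $\eta=\eps p/n^2$, with total failure probability at most $\eps$. Subtract $\eta$ from each estimate and truncate at $0$, obtaining $\hat q$. Then $q_e-2\eta\le\hat q_e\le q_e$ for all $e$, so
\[
w\cdot\hat q\ \ge\ \opt-\eps p\max_ew_e\ \ge\ (1-\eps)\opt .
\]
The analysis uses only that $q$ is the vector of edge probabilities of some random matching contained in $\mc G$. It shows $\E\mu(\mc Q)\ge(1-\eps)\,w\cdot q-60\eps\,\opt$. The vector $\hat q$ is of this form, since we may keep each edge of $\MM(\mc G)$ with probability $\hat q_e/q_e$. So Algorithm~1 run on $\hat q$ achieves $(1-O(\eps))\opt$ in expectation and takes polynomial time. \qed

\end{document}
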